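\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{MM}{Polyharmonic regularity (Mayboroda-Maz'ya)}
\newtheorem*{FLS}{Weighted Formula (Frank-Lieb-Seiringer)}
\newtheorem*{spectral}{Spectral Formula}
\newtheorem*{endpoint}{Endpoint Lemma}
\newtheorem*{interior}{Interior Estimate}
\newtheorem*{Eil}{Positivity criterion (Eilertsen)}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\def\mysection#1{\par\medskip\noindent{\bf #1.}\par\smallskip}
\def\ep{\varepsilon}
\def\real{{\mathbb R}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\Q{{\mathcal Q}}
\def\W{{\mathcal W}}
\def\Ho{\mathring H^s}
\def\Re{\operatorname{Re}}
\def\dist{\operatorname{dist}}
\def\la{\langle}
\def\ra{\rangle}
\begin{document}

\title[Weighted positivity and the fractional Laplacian]
{Weighted positivity and the fractional Laplacian:\\
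sharp regularity in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The optimal H\"older exponent is determined for the Dirichlet problem for
$(-\Delta)^s$ on an arbitrary bounded open set in $\real^n$, for every real
$s\ge n/2$. With $\sigma=s-n/2$ it equals $\sigma+\dist(\sigma,{\mathbb Z})$.
For $s<n/2$, Wiener's condition is shown to be necessary and sufficient for
boundary regularity on an open set of orders. This set contains every order when
$n\le7$, and for each $n\ge8$ it contains orders at which weighted positivity is
false. The proofs transfer a ground state representation to the dilation group.
\end{abstract}
\maketitle

Boundary regularity for the fractional Laplacian $(-\Delta)^s$ is well understood
when the domain is smooth \cite{RS,G}, and for $s\le1$ potential theory handles
arbitrary open sets. For $s>1$ the maximum principle is lost \cite{AJS}, and what
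is known without geometric assumptions rests on weighted integral inequalities.
Maz'ya \cite{M} and Eilertsen \cite{E1,E2} used them to obtain boundedness and
Wiener-type theorems for certain orders $s<n/2$. Mayboroda and Maz'ya
\cite{MM1,MM2} found the optimal smoothness for integers $s\ge n/2$. This leaves
open the optimal smoothness for the non-integer orders $s\ge n/2$, and that problem
is solved here in every dimension $n\ge2$. The method comes from Beckner's
treatment \cite{B} of Pitt's inequality and the Frank-Lieb-Seiringer formula: divide
by a power of $|x|$, and use dilation invariance to read the resulting form as a
convolution on the multiplicative group. For large $s$ the convolution kernel has
no useful sign, but the argument of its multiplier can be estimated by Euler's
product for the sine. The same framework gives both directions of Wiener's test for
$s<n/2$, and carries the test past the range of weighted positivity.

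\mysection{1. Sharp regularity}

Let $n\ge2$ and let $L=(-\Delta)^s$ have symbol $|\xi|^{2s}$. Functions are real.
For a bounded open set $\Omega$, let $\Ho(\Omega)$ be the closure of
$C_c^\infty(\Omega)$ in $H^s(\real^n)$. The Dirichlet problem is
\begin{equation}\label{eq:D}
u\in\Ho(\Omega),\qquad \la Lu,\phi\ra=\la f,\phi\ra\quad
\text{for all }\phi\in\Ho(\Omega).
\end{equation}
It has a unique solution for $f\in H^{-s}(\real^n)$, and so for
$f\in L^p(\Omega)$ with $p>\max(1,n/2s)$. Throughout,
$$\sigma=s-\frac n2,\qquad \beta=\dist\big(\sigma,\{0,1,2,\dots\}\big),\qquad
\gamma=\sigma+\beta .$$
For an integer $k\ge1$ the symbol $C^k$ will stand for $C^{k-1,1}$, and $C^0$
for $L^\infty$.

\begin{thm}\label{thm:main}
Let $s\ge n/2$ and $1<p<\infty$. For every open set $\Omega\subset\real^n$ of
diameter at most $1$, the solution of \eqref{eq:D} satisfies
\begin{equation}\label{eq:main}
\|u\|_{C^\gamma(\real^n)}
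+\sup_{x\in\Omega}\frac{|u(x)|}{\dist(x,\partial\Omega)^\gamma}
\le C(n,s,p)\,\|f\|_{L^p(\Omega)} .
\end{equation}
The exponent is optimal: for every such $n$ and $s$ there are $\Omega$ and
$f\in L^\infty(\Omega)$ for which $u$ lies in no class $C^{\gamma'}(\real^n)$ with
$\gamma'>\gamma$.
\end{thm}

Sobolev embedding gives the exponent $\sigma$, and falls short of it when $\sigma$
is an integer. The theorem says that the equation doubles the fractional part of
$\sigma$ until the next integer is reached. In the plane, for example, solutions are
of class $C^{2s-2}$ for $1<s\le3/2$ and Lipschitz for $3/2\le s\le2$. Two earlier
results explain the statement and the method, though neither is used in the proof.

\begin{MM}
Let $s\ge n/2$ be an integer, $\Omega$ a bounded domain and
$f\in C_c^\infty(\Omega)$. Then the derivatives of $u$ of order $s-\frac n2+\frac12$
are bounded if $n$ is odd, and those of order $s-\frac n2$ are bounded if $n$ is
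even.
\end{MM}

\begin{FLS}
For $0<s<1$, $0<\lambda<n-2s$, $u\in C_c^\infty(\real^n\setminus0)$ and
$v=|x|^\lambda u$,
$$\la Lu,u\ra=4^s\frac{\Gamma(\frac{n-\lambda}2)\Gamma(\frac{\lambda+2s}2)}
{\Gamma(\frac\lambda2)\Gamma(\frac{n-2s-\lambda}2)}\int\frac{u^2}{|x|^{2s}}\,dx
+c_{n,s}\iint\frac{|v(x)-v(y)|^2}{|x-y|^{n+2s}}\,
\frac{dx\,dy}{|x|^\lambda|y|^\lambda}$$
with $c_{n,s}>0$.
\end{FLS}

The second term measures the oscillation of $u$ divided by a ground state. A
substitute for large $s$, with ground state $|x|^\gamma$, is obtained in
section~2. It is converted into Theorem~\ref{thm:main} in section~3.

\mysection{2. Weighted positivity}

Identify $\real^n\setminus0$ with $Z=\real\times S^{n-1}$ by $x=e^{-t}\theta$.
Write $v=\sum v_\ell$, where $v_\ell(t,\cdot)$ is a spherical harmonic of degree
$\ell$. Let $\hat v_\ell(\tau)$ be the unitary Fourier transform in $t$, with kernel
$e^{-i\tau t}$. For functions with values in $L^2(S^{n-1})$, the symbols $|\cdot|$
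and $(\cdot,\cdot)$ refer to that space. The following classical diagonalization is
derived in the appendix.

\begin{spectral}
For $s>0$, $|b|<s+n/2$ and compactly supported $v,y\in H^s(Z)$,
\begin{gather}
\big\la L(|x|^{\sigma+b}v),\,|x|^{\sigma-b}y\big\ra
=\sum_\ell\int_\real m_\ell(b-i\tau)\,(\hat v_\ell,\hat y_\ell)\,d\tau ,
\label{eq:spectral}\\
m_\ell(\zeta)=4^s\,\frac{\Gamma(\frac{A+\zeta}2)\Gamma(\frac{A-\zeta}2)}
{\Gamma(\frac{a+\zeta}2)\Gamma(\frac{a-\zeta}2)},\qquad
a=\ell-\sigma,\quad A=a+2s .\notag
\end{gather}
\end{spectral}

Let $P$ be the operator on $Z$ with multiplier $P_\ell(\tau)=m_\ell(\beta-i\tau)$,
and put $\varrho=(1+\tau^2+\ell^2)^{1/2}$. Since $\Gamma(z+s)/\Gamma(z)\sim z^s$
when $|z|\to\infty$ with $\Re z$ bounded below,
\begin{equation}\label{eq:stirling}
P_\ell(\tau)\,\varrho^{-2s}\to1\quad\text{as }\varrho\to\infty,
\quad\text{locally uniformly in }s .
\end{equation}
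So the set $\D=\{\ell:P_\ell(0)=0\}$ of degenerate modes is finite. For $k=1,2$
define
$$e_{k,\ell}(\tau)=\min(\tau^{2k},1)\,\varrho^{2s}\quad(\ell\in\D),\qquad
e_{k,\ell}(\tau)=\varrho^{2s}\quad(\ell\notin\D).$$

Suppose that $\beta>0$; here any $s>0$ is allowed. Then $m_\ell(0)>0$, and the
product formula for the gamma function gives
\begin{equation}\label{eq:product}
m_\ell(\zeta)=m_\ell(0)\prod_{j\ge0}
\frac{1-\zeta^2/(a+2j)^2}{1-\zeta^2/(A+2j)^2},\qquad
\beta\le|a+2j|<A+2j .
\end{equation}
Thus $m_\ell>0$ on $[0,\beta)$. At most one factor vanishes at $\zeta=\beta$,
because either $a>0$ or $2\beta\le1$. Consequently
\begin{equation}\label{eq:drift}
P_\ell(\tau)=ic_\ell\tau+O(\tau^2),\qquad c_\ell=-m_\ell'(\beta)>0
\qquad(\ell\in\D).
\end{equation}
It will matter that all the $c_\ell$ have the same sign. For $\tau>0$ the number
$P_\ell(\tau)=\overline{P_\ell(-\tau)}$ is non-zero and has argument
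\begin{equation}\label{eq:phase}
\vartheta_\ell(\tau)=\sum_{j\ge0}\big[\omega(a+2j)-\omega(A+2j)\big],\qquad
\omega(x)=\arctan\frac{2\beta\tau}{x^2-\beta^2+\tau^2}.
\end{equation}
Every term of this sum is positive.

\begin{thm}\label{thm:positive}
For $s\ge n/2$ there is $c>0$ such that $\Re P_\ell\ge c\,e_{1,\ell}$ for all
$\ell$ and $\tau$. Hence for $u=|x|^\gamma v\in C_c^\infty(\real^n\setminus0)$,
$$\int_{\real^n}Lu\cdot u\,|x|^{-2\beta}\,dx
\ge c\sum_\ell\int_\real e_{1,\ell}\,|\hat v_\ell|^2\,d\tau .$$
\end{thm}

\begin{proof}
By \eqref{eq:stirling} and continuity, it suffices to prove that
$\Re P_\ell(\tau)>0$ for $\tau\ne0$, and that $\Re P_\ell(\tau)\ge c\tau^2$ near
$\tau=0$ when $\ell\in\D$. If $\beta=0$, then
\begin{equation}\label{eq:betazero}
P_\ell(\tau)=4^s\,\big|\Gamma(\tfrac{A+i\tau}2)\big|^2\Big/
\big|\Gamma(\tfrac{a+i\tau}2)\big|^2 ,
\end{equation}
and both claims follow because the zeros of $1/\Gamma$ are real and simple.

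Let $0<\beta\le\frac12$ and $\tau>0$. Complete the numerator of
\eqref{eq:product} to the two-sided product
$$\prod_{j\in{\mathbb Z}}\Big(1-\frac{\zeta^2}{(a+2j)^2}\Big)
=\frac{\cos\pi\zeta-\cos\pi a}{1-\cos\pi a}.$$
Note that $|\cos\pi a|=\cos\pi\beta$. So for $\zeta=b-i\tau$ with $0\le b\le\beta$,
the number
$$\cos\pi\zeta-\cos\pi a=(\cos\pi b\cosh\pi\tau-\cos\pi a)
+i\sin\pi b\sinh\pi\tau$$
is non-zero and lies in the closed first quadrant. The sum of the arguments of the
factors is continuous in $b$ and vanishes at $b=0$. It follows that
$\sum_{j\in{\mathbb Z}}\omega(a+2j)\le\pi/2$, and therefore
$$0<\vartheta_\ell(\tau)\le\frac\pi2-\omega(A),\qquad
\Re P_\ell(\tau)\ge|P_\ell(\tau)|\sin\omega(A)>0 .$$
For $\ell\in\D$ both factors in the last product are comparable to $\tau$ as
$\tau\to0$, by \eqref{eq:drift} and \eqref{eq:phase}.
\end{proof}

\mysection{3. Dilation invariance and the endpoint estimate}

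On the degenerate modes Theorem~\ref{thm:positive} controls only $\partial_tv$,
while the sharp exponent requires a bound for $v$. That bound will come from a
second weight which depends on $t$.

Let $\|v\|_\kappa^2=\sum\int\varrho^{2\kappa}|\hat v_\ell|^2d\tau$ be the norm of
$H^\kappa(Z)$, and let primes denote $t$-derivatives. Fix an even function
$\chi\ge0$ in $C_c^\infty(-1,1)$ whose translates $\chi_j=\chi(t-j)$,
$j\in{\mathbb Z}$, sum to $1$. Then $\int\chi=1$. Put
$\tilde\chi_j=\chi_{j-1}+\chi_j+\chi_{j+1}$. Two standard facts will be used freely:
multiplication by a function of $t$ which is bounded with all its derivatives is
bounded on each $H^\kappa$, and $\sum_j\|\chi_jv\|_\kappa^2\simeq\|v\|_\kappa^2$.

Fix an even $\varphi\in C_c^\infty(\real)$ with $0\le\varphi\le1$ and $\varphi=1$
near $0$. When $M(v)=\sup_j\|\chi_jv\|_s$ is finite, split
$$v=w+h,\qquad \hat w=\varphi\sum_{\ell\in\D}\hat v_\ell,\qquad
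\E_k(v)=\|h\|_s^2+\|\partial_t^kw\|_0^2\quad(k=1,2).$$
The function $w$ is bounded, and each derivative of $w$ of order at least $k$ has
$L^2$ norm $O(\E_k^{1/2})$. Let $X$ be the class of $v$ with $M(v)+\E_1(v)<\infty$.
For $v\in X$ the transform $\hat v$ is a function on $\tau\ne0$. Using this function,
define $Pv$ by its multiplier and set
$\Q(v)=\sum\int\Re P_\ell\,|\hat v_\ell|^2d\tau$. Then
$$\E_k(v)\simeq\sum_\ell\int e_{k,\ell}|\hat v_\ell|^2d\tau,\qquad
\|Pv\|_{-s}^2\le C\E_1(v).$$

If $\beta>0$, then by \eqref{eq:drift} the part of $Pv$ in the degenerate modes is
$\sum c_\ell w_\ell'+q'$, where
$$\hat q_\ell=(i\tau)^{-1}(P_\ell-ic_\ell\tau\varphi)\,\hat v_\ell
\quad(\ell\in\D),\qquad \|q\|_{-s}^2\le C\E_1(v).$$
Integration by parts gives
\begin{equation}\label{eq:flux}
\la Pv,gv\ra=\la Pv,gh\ra-\la q,gw'\ra-\la q,g'w\ra
-\frac12\int_\real g'\sum_{\ell\in\D}c_\ell|w_\ell|^2\,dt
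\end{equation}
for $g\in C_c^\infty(\real)$. If $v\in H^s$, it suffices that $g$ and its derivatives
be bounded.

Call $(v,F)\in X\times H^{-s}(Z)$ a {\em solution pair\/} if
\begin{equation}\label{eq:pair}
\la Pv-F,gv\ra=0\quad\text{for all }g\in C_c^\infty(\real).
\end{equation}
This relation is all that will be retained of the domain. Call the order $s$
{\em coercive\/} if there are constants $c,C>0$ such that
\begin{equation}\label{eq:coercive}
\Q(v)\ge c\,\E_1(v)-C\|F\|_{-s}^2\quad\text{for every solution pair.}
\end{equation}
By Theorem~\ref{thm:positive}, every $s\ge n/2$ is coercive.

\begin{endpoint}
Let $s$ be coercive, and let $(v,F)$ be a solution pair with $v$ compactly supported
in $\{t>0\}$. Then
$$M(v)\le C\|F\|_*,\qquad\text{where }\ \|F\|_*=\sum_j(1+|j|)\,\|\chi_jF\|_{-s}.$$
Moreover $\E_1(v)\le C\|F\|_*^2$. The constant depends only on $n$ and $s$.
\end{endpoint}

\begin{proof}
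Write $M=M(v)$, $\E=\E_1(v)$, $W=\sup_t|w(t)|$ and $R=\|F\|_*(M+\|F\|_*)$. Since $v$
has compact support, \eqref{eq:pair} holds for every smooth $g$. If $g$ and each of
its derivatives are $O(1+|t|)$, then
\begin{equation}\label{eq:rhs}
|\la Pv,gv\ra|=|\la F,gv\ra|\le C\|F\|_*M\le CR .
\end{equation}
The choice $g=1$ and \eqref{eq:coercive} give $\E\le CR$. Also
\begin{equation}\label{eq:MW}
M^2\le C(W^2+\E),\qquad W^2\le C\sup_j\int\chi_j|w|^2dt+C\E .
\end{equation}
It is enough to prove, uniformly in $j$, that
\begin{equation}\label{eq:claim}
\int\chi_j|w|^2dt\le C\big(R+\E+\E^{1/2}W\big).
\end{equation}
Indeed \eqref{eq:MW} then gives $M^2\le CR$, and the lemma follows.

If $\beta>0$, take $g(t)=\int_t^\infty\chi_j$ in \eqref{eq:flux}. The first two terms
on the right are $O(\E)$ and the third is $O(\E+\E^{1/2}W)$. Since all $c_\ell>0$,
\eqref{eq:claim} follows from \eqref{eq:rhs}.

Now let $\beta=0$. Write $P_\ell=\lambda_\ell^2$ for $\ell\notin\D$ and
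$P_\ell=\tau^2\lambda_\ell^2$ for $\ell\in\D$, with $\lambda_\ell>0$. Then
$\lambda_\ell\simeq\varrho^s$ and $\lambda_\ell\simeq\varrho^{s-1}$ respectively.
Logarithmic differentiation of \eqref{eq:betazero} shows that
$|\lambda_\ell'|+|\lambda_\ell''|\le C\lambda_\ell$ uniformly in $\ell$. Let
$\Lambda$ have multiplier $\lambda_\ell$. Let $\tilde P$ have multiplier
$i\tau\lambda_\ell^2$ for $\ell\in\D$ and $0$ otherwise. With
$y=\sum_{\ell\notin\D}v_\ell+\sum_{\ell\in\D}v_\ell'$,
\begin{equation}\label{eq:split}
\la Pv,gv\ra=\int g\,|\Lambda y|^2dt+\la\Lambda y,[\Lambda,g]y\ra
+\la\tilde Pv,g'v\ra .
\end{equation}
For $j\le-1$ one has $w=-h$ on the support of $\chi_j$, so
$\int\chi_j|w|^2\le\E$. For $j\ge0$ define $g$ by $g''=\chi_{-1}-\chi_j$ and $g=0$
near $-\infty$. Then $0\le g\le2+|t|$, and the derivatives of $g$ are bounded
independently of $j$.

The first term on the right of \eqref{eq:split} is non-negative. For the second,
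write $[\Lambda,g]y=\sum_kz_k$ with $z_k=[\Lambda,g-g(k)]\chi_ky$. Commuting $t-k$
through $\Lambda$ differentiates the multiplier, and $|g-g(k)|\le|t-k|$. Hence
$\|(1+|t-k|)z_k\|_0\le C\|\Lambda\chi_ky\|_0$. By the Cauchy-Schwarz inequality,
$$\|[\Lambda,g]y\|_0^2\le C\sum_k\|(1+|t-k|)z_k\|_0^2
\le C\|\Lambda y\|_0^2\le C\E .$$
So $\la\tilde Pv,g'v\ra\le C(R+\E)$. The multiplier of $\tilde P$ is
$O(\varrho^{2s})$ and satisfies \eqref{eq:drift} with $c_\ell=\lambda_\ell(0)^2$.
Thus \eqref{eq:flux} applies to $\tilde P$ with $g'$ in place of $g$, and gives
$$\int(\chi_j-\chi_{-1})\sum_{\ell\in\D}c_\ell|w_\ell|^2dt
\le C\big(R+\E+\E^{1/2}W\big).$$
The term with $\chi_{-1}$ is $O(\E)$, and \eqref{eq:claim} is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The argument gives \eqref{eq:main} for every coercive $s$ and
$\max(1,n/2s)<p<\infty$. Note that $\delta=2s-\gamma-n/p>0$, since $2s-\gamma\ge n$
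when $s\ge n/2$ and $\gamma=0$ when $s<n/2$.

Place the origin at an arbitrary point of $\partial\Omega$. Exhaust $\Omega$ by open
sets $\Omega_k\Subset\Omega$, and let $u_k$ solve \eqref{eq:D} on $\Omega_k$. Then
$u_k$ is the orthogonal projection of $u$ onto $\Ho(\Omega_k)$ for the energy norm,
so $u_k\to u$ in $H^s$. Put
$$v_k=|x|^{-\gamma}u_k,\qquad F=|x|^{2s-\gamma}f ,$$
with $f$ extended by zero. Test the equation with $|x|^{-2\beta}g(t)u_k$. By
\eqref{eq:spectral}, $(v_k,F)$ is a solution pair. Sobolev embedding gives
$$\|\chi_jF\|_{-s}\le C\|\chi_jF\|_{L^p(Z)}\le Ce^{-\delta j}\|f\|_{L^p},$$
and $\chi_jF=0$ for $j<0$. So $M(v_k)\le C\|f\|_{L^p}$ by the Endpoint Lemma.
Letting $k\to\infty$,
\begin{equation}\label{eq:morrey}
\int_{B_r(x_0)}|u|\,dx\le Cr^{n+\gamma}\|f\|_{L^p}
\qquad(x_0\in\partial\Omega,\ r>0).
\end{equation}

Let $x\in\Omega$, $d=\dist(x,\partial\Omega)$ and $U(z)=u(x+dz)$. Then
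$\|LU\|_{L^p(B_1)}\le d^\gamma\|f\|_{L^p}$. Summing \eqref{eq:morrey} over dyadic
radii, with $x_0$ nearest to $x$, and using $\gamma<2s$,
$$\int|U(z)|(1+|z|)^{-n-2s}dz\le Cd^\gamma\|f\|_{L^p}.$$
The Interior Estimate of the appendix now yields
\begin{equation}\label{eq:scaled}
\|U\|_{C^{\gamma+\ep}(B_{1/2})}\le Cd^\gamma\|f\|_{L^p}
\end{equation}
for a small $\ep>0$. In particular $|\nabla^ju(x)|\le Cd^{\gamma-j}\|f\|_{L^p}$ for
$0\le j\le\gamma$. This proves \eqref{eq:main} if $\gamma=0$. Otherwise let $k$ be
the largest integer smaller than $\gamma$. These bounds show that $u$, extended by
zero, has continuous derivatives up to order $k$ which vanish off $\Omega$. The
H\"older condition of order $\gamma-k$ for $\nabla^ku$ at two points $x,x'$ follows
from \eqref{eq:scaled} if $|x-x'|$ is less than half the larger of their distances
to the complement. Otherwise it follows from the bound on $|\nabla^ku|$.

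To see that $\gamma$ is optimal, first take $\Omega=B_1\setminus0$ and $u=\eta V$,
where $\eta\in C_c^\infty(B_1)$ equals $1$ near $0$ and $V$ is homogeneous of degree
$\gamma$.

If $\gamma$ is an integer, let $V=x_1^\gamma$. Since $\gamma\ge\sigma$, the functions
$\eta(2^jx)V$ are bounded in $H^s$ and tend weakly to $0$. Hence
$u\in\Ho(\Omega)$, and $Lu$ is bounded.

If $\gamma$ is not an integer, then $\gamma=2\sigma-k>\sigma$ with
$k=\lfloor\sigma\rfloor$. Let $V=|x|^{2\sigma-2k}H(x)$, with $H\ne0$ a homogeneous
harmonic polynomial of degree $k$. The smooth dyadic pieces of $u$ have $H^s$ norms
$O(2^{-j(\gamma-\sigma)})$, so $u\in\Ho(\Omega)$. Away from the origin the Fourier
transform of $V$ is a multiple of $H(\xi)|\xi|^{-2s}$, and that of $(1-\eta)V$
decreases rapidly at infinity. So $Lu$ is a multiple of $H(\partial)\delta_0$ plus a
bounded function.

In both cases $f=Lu|_\Omega$ is bounded. Let $u_\ep$ be the solution on
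$\{\ep<|x|<1\}$ with the same $f$, so that $u_\ep\to u$ in $H^s$. For non-integer
$\gamma'>\gamma$ the norms $\|u_\ep\|_{C^{\gamma'}(B_1)}$ are unbounded. Otherwise
Taylor's formula at $0$ would give $|u_\ep|\le C|x|^{\gamma'}$, and the same bound
for $u$. Choose disjoint balls $B(z_i,2r_i)$ in $B_{1/2}$ and non-integers
$\gamma_i\downarrow\gamma$, and form
$$\sum_i2^{-i}r_i^{2s}\,u_{\ep_i}\big((x-z_i)/r_i\big).$$
Off the diagonal the kernel of $L$ is a multiple of $|x-y|^{-n-2s}$. So for any
$\ep_i$ this sum solves \eqref{eq:D} on the union of the corresponding annuli, with
bounded data. Choose $\ep_i$ so that the $i$th term has $C^{\gamma_i}$ norm larger
than $i$ on $B(z_i,r_i)$. Then the sum lies in no $C^{\gamma'}$ with
$\gamma'>\gamma$.
\end{proof}

\mysection{4. Wiener's test}

Now let $s<n/2$. Then $\gamma=0$, $\beta=n/2-s$ and $\D=\{0\}$, so $w$ is a scalar
function of $t$. The weight $|x|^{-2\beta}$ is a multiple of the fundamental
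solution. Following \cite{M}, call $0\in\partial\Omega$ {\em regular\/} if
$u(x)\to0$ as $x\to0$ in $\Omega$ for every $f\in C_c^\infty(\Omega)$. Put
\begin{gather*}
\operatorname{cap}K=\inf\{\la L\phi,\phi\ra:\phi\in C_c^\infty(\real^n),\
\phi=1\text{ near }K\},\\
K_j=\{e^{-j-1}\le|x|\le e^{-j+1}\}\setminus\Omega,\qquad
\kappa_j=e^{j(n-2s)}\operatorname{cap}K_j ,\\
D=\psi(s+\beta)+\psi(1)-\psi(s)-\psi(\beta),\qquad\psi=(\ln\Gamma)'.
\end{gather*}

\begin{thm}\label{thm:wiener}
For each $n$ there is an open set $\W_n\subset(0,n/2)$, containing every $s$ with
$D\ge0$, with the following property. If $s\in\W_n$ and $\Omega$ is any bounded open
set, then
\begin{equation}\label{eq:bounded}
\|u\|_{L^\infty}\le C(n,s,p,\operatorname{diam}\Omega)\,\|f\|_{L^p(\Omega)},
\qquad n/2s<p<\infty,
\end{equation}
and $0\in\partial\Omega$ is regular if and only if $\sum_{j\ge0}\kappa_j=\infty$.
\end{thm}

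As a function of two variables, $D$ decreases in each of $s$ and $\beta$. On the line
$s+\beta=n/2$ it is convex, with minimum at $s=n/4$. This minimum is
$4\ln2+\frac25-\pi>0$ for $n=7$ and $-\frac16$ for $n=8$. So $\W_n=(0,n/2)$ for
$n\le7$, and for every $n\ge8$ the set $\W_n$ contains orders with $D<0$. At those
orders weighted positivity fails, by the next result. A proof is included because
the quantitative form is needed.

\begin{Eil}
If $D\ge0$, then $\Re P_\ell\ge c\,e_{2,\ell}$ for some $c>0$. If $D<0$, then
$\Re P_0(\tau)<0$ for small $\tau\ne0$.
\end{Eil}

\begin{proof}
For $\tau>0$ put $\alpha(x)=\arctan\frac\tau{2x+\ell}$. Then \eqref{eq:phase} reads
$$\vartheta_\ell=\alpha(0)-\sum_{j\ge0}
\big[\alpha(j+s)+\alpha(j+\beta)-\alpha(j+s+\beta)-\alpha(j+1)\big].$$
Therefore
\begin{gather*}
\alpha(0)-\vartheta_\ell=2\tau\int_0^\infty N(x)\,G(x)\,\frac{dx}{x^2},\qquad
G(x)=\frac{x^2}{(2x+\ell)^2+\tau^2},\\
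N(x)=\sum_{j\ge0}\big[1_{x>j+s}+1_{x>j+\beta}-1_{x>j+s+\beta}-1_{x>j+1}\big].
\end{gather*}
Here $N$ is bounded and vanishes near $0$, $\int Nx^{-2}dx=D$, and $G$ is strictly
increasing. Also $\alpha(0)\le\pi/2$, with equality for $\ell=0$. Hence
$\pi/2-\vartheta_0=\tau D/2+O(\tau^3)$, which gives the second assertion.

Let $D\ge0$, $s_1=\min(s,\beta)$ and $s_2=\max(s,\beta)$. Then $s_1<2$, since
$D=-\frac16$ at $s=\beta=2$. If $s_1\le1$, then $N\ge0$ and $N\not\equiv0$. If
$1<s_1<2$, then
$$N=\sum_j1_{(j+s_2,\,j+s_2+s_1]}-\sum_j1_{(j+1,\,j+s_1]} .$$
The first intervals cover $(s_2,\infty)$ and the second are disjoint. So $N\le0$ to
the left of $s_2$ and $N\ge0$ to the right, and
$$\int NG\,x^{-2}dx\ge\int N(x)\,[G(x)-G(s_2)]\,x^{-2}dx>0 .$$
The last integrand is non-negative. For $\ell=0$ and $\tau\le1$ the interval
$(1,s_1)$ contributes at least $c\tau^2$. In both cases
$0<\vartheta_\ell<\pi/2$, and $\pi/2-\vartheta_0\ge c\tau^3$ for small $\tau$. Now use
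\eqref{eq:stirling} and \eqref{eq:drift}.
\end{proof}

Thus positivity is first lost on slowly varying radial functions. The next lemma
shows that a solution pair cannot consist mainly of such a function.

\begin{lem}\label{lem:reverse}
For $0<s<n/2$ every solution pair satisfies
$$\E_1(v)\le C\big(\E_2(v)+\|F\|_{-s}^2\big),$$
with $C$ locally bounded in $s$.
\end{lem}

\begin{proof}
Put $a_j=w(j)$, $b_j=w'(j)$ and
$$\ep_j=\big\|\tilde\chi_j\,[v-a_j-b_j(t-j)]\big\|_s
+\big\|\tilde\chi_j\,[Pv-F-c_0b_j]\big\|_{-s}.$$
By \eqref{eq:drift}, $\|Pv-c_0w'\|_{-s}^2\le C\E_2$. Together with Taylor's formula
for $w$ this gives $\sum\ep_j^2\le C(\E_2+\|F\|_{-s}^2)$. Take $g=\chi_j$ and
$g=(t-j)\chi_j$ in \eqref{eq:pair}. Since $\chi$ is even, the principal terms are
fixed positive multiples of $c_0a_jb_j$ and $c_0b_j^2$. Hence
$$|b_j|\,(|a_j|+|b_j|)\le C\ep_j\,(|a_j|+|b_j|+\ep_j),$$
which forces $|b_j|\le C'\ep_j$. Finally
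$\|w'\|_0^2\le C\sum b_j^2+C\|w''\|_0^2$. All constants are locally bounded in $s$,
since $c_0$ is positive and continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wiener}]
Suppose that $D\ge0$ at the order $s_0$. For each $\ell$ the quotient
$\Re P_\ell/e_{1,\ell}$ is continuous in $(\tau,s)$, because $\Re P_0$ is smooth, even
and zero at $\tau=0$. By \eqref{eq:stirling} it is continuous in $s$ uniformly in
$(\ell,\tau)$. So there is $c>0$ such that, for any $\ep>0$ and all $s$ close enough
to $s_0$,
$$\Q(v)\ge c\,\E_2(v)-\ep\,\E_1(v)\qquad(v\in X).$$
By Lemma~\ref{lem:reverse}, all orders near $s_0$ are coercive. Let $\W_n$ be the
interior of the set of coercive orders in $(0,n/2)$. For $s\in\W_n$ the proof of
Theorem~\ref{thm:main} gives \eqref{eq:bounded}.

That proof has two further consequences. First, suppose that
$0\notin\Omega\subset B_2$ and $f=f_1+f_2$, where $f_2\in H^{-s}(\real^n)$ vanishes on
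$B_{1/2}$. Then
\begin{equation}\label{eq:local}
\sup_{\Omega\cap B_{1/8}}|u|\le C\big(\|f_1\|_{L^\infty}+\|f_2\|_{H^{-s}}\big).
\end{equation}
Indeed for $x\in\Omega\cap B_{1/8}$ the nearest boundary point and the ball $B_d(x)$
lie in $B_{1/4}$. So $f_2$ does not enter the interior estimate, and after being cut
off outside $B_3$ it contributes to boundedly many terms of $\|F\|_*$.

Second, when $0\in\partial\Omega$ the approximations $u_k$ have bounded $M$ and
$\E_1$. Since $Pv$ is a bounded linear function of $(h,w')$, weak convergence shows
that $u\in X$ and
\begin{equation}\label{eq:transfer}
\la Pu,y\ra=\la Lu,|x|^{2s-n}y\ra\quad
\text{for compactly supported }y\in H^s(Z).
\end{equation}
Note also that by scaling and the Sobolev inequality, $\kappa_j$ is comparable to
the infimum of $\|\phi\|_s^2$ over smooth $\phi$ supported in $\{|t-j|\le2\}$ and
equal to $1$ near $K_j$.

\smallskip
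{\em Sufficiency.} Let $\sum\kappa_j=\infty$ and write $u=w+h$. Approximating $u$ by
functions in $C_c^\infty(\Omega)$ gives
$$\kappa_j\,w(j)^2\le C\|\tilde\chi_j(w(j)-u)\|_s^2 .$$
The right-hand sides have sum at most $C\E_1(u)$, so $w(j)\to0$ along a sequence
$j\to\infty$. Along this sequence the functions $U_j(x)=u(e^{-j}x)$ are uniformly
bounded and tend to $0$ in $H^s_{\rm loc}(\real^n\setminus0)$. In particular
\begin{equation}\label{eq:tail}
\int|U_j|\,(1+|x|)^{-n-2s}dx\to0 .
\end{equation}
Let $\eta\in C_c^\infty(B_2)$ equal $1$ on $B_1$. Then $\eta U_j$ solves
\eqref{eq:D} on $e^j\Omega\cap B_2$ with data
$e^{-2sj}\eta f(e^{-j}\cdot)+[L,\eta]U_j$. Take a smooth partition of unity
$\zeta_0+\zeta_1+\zeta_2=1$ with supports in $\{|x|<0.9\}$, $\{0.8<|x|<4\}$ and
$\{|x|>3\}$. By \eqref{eq:tail} the terms
$$[L,\eta]\zeta_0U_j=(1-\eta)L\zeta_0U_j,\qquad
[L,\eta]\zeta_2U_j=-\eta L\zeta_2U_j$$
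tend to $0$ uniformly. The term $[L,\eta]\zeta_1U_j$ tends to $0$ in $H^{-s}$, and
uniformly on $B_{0.7}$. So \eqref{eq:local} gives $\sup_{B_{1/8}}|U_j|\to0$, which
means that $u(x)\to0$ as $x\to0$.

\smallskip
{\em Necessity.} Suppose that $\sum\kappa_j<\infty$ and that $0$ is regular. By
\eqref{eq:bounded} and density, $u(x)\to0$ as $x\to0$ for every bounded $f$. Choose
smooth $\phi_j$ equal to $1$ near $K_j$ with $\|\phi_j\|_s^2\le C\kappa_j+2^{-j}$,
and set
$$\eta=\sum_{j\ge T}\chi_j,\qquad\phi=\sum_{j\ge T}\chi_j\phi_j,\qquad
\delta=\|\phi\|_s .$$
Then $\delta\to0$ as $T\to\infty$. As a function on $\real^n$, $\eta$ is a smooth
cutoff equal to $1$ near $0$. Approximation by partial sums shows that it too
satisfies \eqref{eq:transfer}. Let $u$ solve \eqref{eq:D} with $f=L\eta$, and put
$$v=\eta-\phi-u,\qquad F=-P\phi .$$
For $g\in C_c^\infty(\real)$ one has $gv\in\Ho(\Omega)$. So $(v,F)$ is a solution
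pair by \eqref{eq:transfer}. In the splitting $v=w+h$ one has $w(-\infty)=0$ and,
by regularity, $w(+\infty)=1$.

Use $g=\sum_{|j|\le J}\chi_j$ in \eqref{eq:flux} and let $J\to\infty$. Then $gh\to h$
and $gw'\to w'$ in $H^s$, while $g'w\to0$ weakly. By Plancherel's theorem
$\la Pv,h\ra-\la q,w'\ra=\Q(v)$. Therefore
$$\la Pv,gv\ra\to\Q(v)+\tfrac12c_0|S^{n-1}| .$$
On the other hand $\|F\|_{-s}\le C\delta$. Since $P_0(0)=0$, the radial part of $F$
is $\tilde F'$ with $\|\tilde F\|_{-s}\le C\delta$. So
$\la F,gv\ra\to\la F,h\ra-\la\tilde F,w'\ra$, which is $O(\delta\E_1(v)^{1/2})$.
With \eqref{eq:coercive} this gives
$$c\,\E_1(v)+\tfrac12c_0|S^{n-1}|\le C\delta\,\E_1(v)^{1/2}+C\delta^2 .$$
Hence $c_0\le C\delta^2$, which is false for large $T$.
\end{proof}

\begin{remarks}
Testing the equation with the solution times a homogeneous weight is Maz'ya's method.
He proved Wiener's test in both directions for differential operators that are
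positive with the weight of their fundamental solution. For $(-\Delta)^m$ with
$m\ge2$ and $n>2m$ this covers $n=5,6,7$ when $m=2$, and $n=2m+1,2m+2$ when $m>2$.
He asked whether the hypothesis can be weakened \cite{M}. Li \cite{Li} has recently
found unbounded solutions at points satisfying Wiener's condition, for certain
integer orders outside this list. So some restriction on $s$ is needed in
Theorem~\ref{thm:wiener}.

For fractional orders, Eilertsen \cite{E1} proved sufficiency of Wiener's condition
for $s\in(0,1)\cup[n/2-1,n/2)$. The range of weighted positivity is the subject of
\cite{E1,E2}, and no novelty is claimed here for the criterion $D\ge0$ or for
sufficiency in that range. For $s\le1$ the test is classical; see \cite{La} and also
\cite{Bj}. Theorem~\ref{thm:wiener} adds necessity for non-integer $s>1$, and both
directions at orders where weighted positivity fails. The proof gives no numerical
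size for the part of $\W_n$ where $D<0$, and the exact range of the test for
$n\ge8$ is not determined here.

For integer $s$, Theorems~\ref{thm:main} and~\ref{thm:positive} are due in substance
to Mayboroda and Maz'ya \cite{MM1,MM2}, and the argument above is a short new proof.
The use of a second weight $g(t)$, with linear growth in the case $\beta=0$, comes
from their work, as does the punctured ball as a test domain. Their inequalities are
proved by integration by parts in a differential operator. The sine product and
identity \eqref{eq:flux} take its place here. The Weighted Formula is from
\cite{FLS}, in the form given in \cite{B}; its gamma quotient is
$m_0(-\sigma-\lambda)$. The diagonalization \eqref{eq:spectral} goes back to the
calculation of sharp Hardy-Pitt constants by Herbst \cite{H}, Beckner \cite{B95} and
Yafaev \cite{Y}.
\end{remarks}

\section*{Appendix}

Two standard tools were used above. In both proofs one needs the fact that $L$ maps a
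Schwartz function to a smooth function which is $O((1+|x|)^{-n-2s})$ together with
all its derivatives.

\begin{proof}[Proof of the Spectral Formula]
Let $Y$ be a spherical harmonic of degree $\ell$, extended with homogeneity $0$. By
Bochner's relation (\cite{SW}, Chapter~IV, Theorem~4.1), for $0<\Re\alpha<n$ the
unitary Fourier transform of $|x|^{-\alpha}Y$ is
$i^{-\ell}k(\alpha)|\xi|^{\alpha-n}Y$, where
$$k(\alpha)=2^{n/2-\alpha}\,\Gamma\Big(\frac{\ell+n-\alpha}2\Big)\Big/
\Gamma\Big(\frac{\ell+\alpha}2\Big).$$
So for $u\in C_c^\infty(\real^n\setminus0)$, with Euclidean Fourier transform
${\mathcal F}u$,
$$\int u\,|x|^{-\alpha}Y\,dx
=i^{\ell}k(\alpha)\int{\mathcal F}u\,|\xi|^{\alpha-n}Y\,d\xi ,$$
and this extends meromorphically to $\Re\alpha>0$. The same identity holds for $Lu$
when $0<\Re\alpha<n$. Comparing the two,
$$\int Lu\,|x|^{-\alpha}Y\,dx
=\frac{k(\alpha)}{k(\alpha+2s)}\int u\,|x|^{-\alpha-2s}Y\,dx .$$
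Both sides are analytic for $-2s<\Re\alpha<n$. For $\alpha=\zeta-\sigma$ the quotient
is $m_\ell(\zeta)$. Take $\zeta=b-i\tau$ and $u=|x|^{\sigma+b}v$. The identity then
says that the map $v\mapsto|x|^{n+\sigma-b}Lu$ has multiplier $m_\ell(b-i\tau)$.
Plancherel's theorem on $Z$ gives \eqref{eq:spectral} for smooth $v,y$. The general
case follows by density, since the norms of $H^s(Z)$ and $H^s(\real^n)$ are
equivalent for functions supported in a fixed compact subset of $Z$.
\end{proof}

\begin{interior}
For $U\in H^s(\real^n)$, $1<p<\infty$ and $0<\nu<2s-n/p$,
$$\|U\|_{C^\nu(B_{1/2})}\le C\|LU\|_{L^p(B_1)}
+C\int_{\real^n}|U(z)|(1+|z|)^{-n-2s}dz .$$
\end{interior}

\begin{proof}
Let $\eta\in C_c^\infty(B_{1/2})$ equal $1$ near $0$. The convolution kernel of the
multiplier $(1-\eta(\xi))|\xi|^{-2s}$ agrees with a Schwartz function outside any
neighborhood of the origin. Let $\Psi$ be its product with $\eta(x)$. The multiplier
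of $\Psi$ differs from the original one by a Schwartz function. So convolution with
$\Psi$ maps $L^p$ into the Bessel potential space $H^{2s,p}\subset C^\nu$. Moreover
$\Xi=\delta_0-L\Psi$ has the form $S_1+LS_2$ with Schwartz functions $S_1,S_2$. The
estimate follows from the identity $U=\Xi*U+\Psi*(1_{B_1}LU)$ on $B_{1/2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJS} N. Abatangelo, S. Jarohs and A. Salda\~na,
{\em On the loss of maximum principles for higher-order fractional Laplacians},
Proc. Amer. Math. Soc. {\bf146} (2018), 4823--4835.

\bibitem{B95} W. Beckner, {\em Pitt's inequality and the uncertainty principle},
Proc. Amer. Math. Soc. {\bf123} (1995), 1897--1905.

\bibitem{B} W. Beckner,
{\em Pitt's inequality and the fractional Laplacian: sharp error estimates},
Forum Math. {\bf24} (2012), 177--209.

\bibitem{Bj} J. Bj\"orn,
{\em Boundary estimates and a Wiener criterion for the fractional Laplacian},
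arXiv:2107.04364.

\bibitem{E1} S. Eilertsen, {\em On weighted positivity and the Wiener regularity of a
boundary point for the fractional Laplacian}, Ark. Mat. {\bf38} (2000), 53--75.

\bibitem{E2} S. Eilertsen, {\em On weighted fractional integral inequalities},
J. Funct. Anal. {\bf185} (2001), 342--366.

\bibitem{FLS} R. L. Frank, E. H. Lieb and R. Seiringer,
{\em Hardy-Lieb-Thirring inequalities for fractional Schr\"odinger operators},
J. Amer. Math. Soc. {\bf21} (2008), 925--950.

\bibitem{G} G. Grubb, {\em Fractional Laplacians on domains, a development of
H\"ormander's theory of $\mu$-transmission pseudodifferential operators},
Adv. Math. {\bf268} (2015), 478--528.

\bibitem{H} I. W. Herbst,
{\em Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$},
Comm. Math. Phys. {\bf53} (1977), 285--294.

\bibitem{La} N. S. Landkof, {\em Foundations of Modern Potential Theory},
Springer, 1972.

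\bibitem{Li} H. Li, {\em Counterexamples for polyharmonic Dirichlet problems and
$m$-harmonic capacity}, arXiv:2611.39554.

\bibitem{MM1} S. Mayboroda and V. Maz'ya, {\em Boundedness of the gradient of a
solution and Wiener test of order one for the biharmonic equation},
Invent. Math. {\bf175} (2009), 287--334.

\bibitem{MM2} S. Mayboroda and V. Maz'ya,
{\em Regularity of solutions to the polyharmonic equation in general domains},
Invent. Math. {\bf196} (2014), 1--68.

\bibitem{M} V. Maz'ya, {\em The Wiener test for higher order elliptic equations},
Duke Math. J. {\bf115} (2002), 479--512; also the ICM 2002 lecture of the same title,
arXiv:math/0304395.

\bibitem{RS} X. Ros-Oton and J. Serra, {\em The Dirichlet problem for the fractional
Laplacian: regularity up to the boundary},
J. Math. Pures Appl. {\bf101} (2014), 275--302.

\bibitem{SW} E. M. Stein and G. Weiss,
{\em Introduction to Fourier Analysis on Euclidean Spaces},
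Princeton University Press, 1971.

\bibitem{Y} D. Yafaev, {\em Sharp constants in the Hardy-Rellich inequalities},
J. Funct. Anal. {\bf168} (1999), 121--144.

\end{thebibliography}
\end{document}
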